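# The Noether–Castelnuovo theorem for noncommutative planes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every birational map between Sklyanin planes that are not finite over their centres is a composite of quadratic Cremona transformations, linear isomorphisms and inner automorphisms. We also classify the elliptic algebras of degree at least three that are birational to such a plane. Up to equivalence of orders, they are the blowups of the plane and Van den Bergh's noncommutative quadrics. Both results come from a noncommutative form of Noether's inequality.

## 1. Introduction

The field $k$ is algebraically closed of characteristic zero.

A *Sklyanin algebra* is a three-dimensional quadratic regular algebra $S$ attached to a smooth cubic $E$ and a translation of infinite order. It has a central element $g\in S_3$ such that $S/gS$ is a twisted homogeneous coordinate ring of $E$.

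An *elliptic algebra of degree $e$* is a connected graded domain $T$ with a central element $g\in T_1$ such that $T/gT\cong B(E,\mathcal M,\theta)$, where $\deg\mathcal M=e$ and $\theta$ has infinite order. We always assume $e\ge3$. These algebras are the anticanonical rings of noncommutative del Pezzo surfaces. The standard examples are:

- the *blowups* $S^{(3)}(\delta)$ of [Ro], of degree $9-\deg\delta$, generated by the elements of $S_3$ that vanish on an effective divisor $\delta$;
- the anticanonical rings of the quadrics of [V2], of degree $8$.

The *function field* of such an algebra is the degree-zero part of its graded quotient ring. A *birational map* is a $k$-isomorphism of function fields. The Sklyanin function field $D$ is the generic entry in Artin's conjectural list of noncommutative surfaces [Ar].

### Previous results

Van den Bergh [V1] constructed blowups and raised the problem of a noncommutative version of Zariski's factorization theorem. Rogalski, Sierra and Stafford [RSS1] constructed blowdowns, and noted that no such theorem was available.

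Particular birational maps are known. The quadratic Cremona transformation and the maps between quadrics and planes were constructed in [PV, P, RSS2]. Rains [Ra1] developed the geometry of surfaces that are given as iterated blowups. These works do not describe an arbitrary isomorphism of function fields.

In [RSS3] planes and quadrics are shown to be minimal models. The authors expect them to be the only ones in their birational class, up to Veronese rings and certain endomorphism rings. Rains [Ra2] constructs elliptic algebras from noncommutative del Pezzo surfaces and conjectures that his construction is exhaustive.

### Results

A *plane in $D$* is a sequence of subspaces $V_i=z_iS_1z_{i+1}^{-1}\subset D$, where $S$ is a Sklyanin algebra whose function field has been identified with $D$ in an arbitrary way (see §2.3). Two planes are *equivalent* if $V'_i=c_iV_{i+r}c_{i+1}^{-1}$ for some $r\in\mathbb Z$ and $c_i\in D^\times$.

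For every effective divisor $\delta$ of degree three on $E$, the conics through $\delta$ define a new plane $V^\delta$, the *quadratic transform* of $V$ (§4). Fix a plane $V$. Call $\varphi\in\operatorname{Aut}_kD$ *linear* if $\varphi(V)$ is equivalent to $V$, and *quadratic* if $\varphi(V)$ is equivalent to some $V^\delta$.

**Theorem A.** *Let $V,V'$ be planes in $D$. A finite sequence of quadratic transformations carries $V$ to a plane equivalent to $V'$. Consequently $\operatorname{Aut}_kD$ is generated by the linear and the quadratic automorphisms. The linear automorphisms contain the inner ones, with quotient $(\mathbb Z/3)^3$.*

Together with the projections from quadrics to planes in [P], this also factors every birational map involving quadrics with function field $D$.

**Theorem B.** *Let $T$ be an elliptic algebra of degree $e\geq 3$ that is birational to a Sklyanin algebra. Then $e\le9$, and there is a nonzero graded left ideal $I\subset T$ such that one of the following holds:*

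1. *$\operatorname{End}_T(I)$ is a blowup $S^{(3)}(\delta)$ of a Sklyanin algebra, with $\deg\delta=9-e$;*
2. *$e=8$ and $\operatorname{End}_T(I)$ is the anticanonical ring of a Van den Bergh quadric.*

*In particular, $T$ is equivalent as an order to one of the standard examples.*

No smoothness or hereditary hypothesis on $T$ is needed. The classification is up to equivalence of orders, not isomorphism. We do not treat planes attached to singular cubics, or Artin's conjecture itself.

### Method

A birational map gives two orders $\Lambda,R\subset D$. We study finitely generated $\Lambda$–$R$-subbimodules of $D$ of minimal growth. Such a bimodule restricts on $E$ to a finitely supported sheaf of $\Lambda$-modules, and this sheaf defines base points and multiplicities.

Multiplying by a bimodule for the inverse map gives Noether's inequality (§6). The classical strategy of Noether and Castelnuovo then applies, once we show that the quadratic transformation at the three largest multiplicities lowers the degree (§7).

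## 2. Preliminaries

### 2.1. Quoted facts

Let $H$ be a Sklyanin algebra (put $s=3$) or an elliptic algebra (put $s=1$). Thus $g\in H_s$.

**(F1)** [ATV1, ATV2, AV] The algebra $H$ is a noetherian domain generated in degree one. The ring $B=H/gH$ is a domain, its nonzero graded ideals have finite codimension, and $\operatorname{QGr}B\simeq\operatorname{Qch}E$.

A Sklyanin algebra $S$ has global dimension three, and $k$ has a linear resolution of ranks $1,3,3,1$. For finitely generated graded $N$, we have $\operatorname{GKdim}\operatorname{Ext}^i(N,S)\le3-i$, and $\operatorname{Ext}^i(N,S)=0$ for $i<3-\operatorname{GKdim}N$.

**(F2)** [ATV2, §7; RSS3] The ring $S[g^{-1}]_0$ is simple and hereditary.

**(F3)** [BP; V2, §§4–5] Let $\tau\in\operatorname{Pic}^0E$ have infinite order. Let $(N_i)_{i\in\mathbb Z}$ be line bundles of one of two kinds:

- $\deg N_i=3$ and $N_{i+1}\cong N_i\otimes\tau$;
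- $\deg N_i=2$, $N_{i+1}\not\cong N_i$ and $N_{i+2}\cong N_i\otimes\tau$.

Put $\bar C_{ij}=H^0(N_i\otimes\dots\otimes N_{j-1})$. Let $C$ be the $\mathbb Z$-algebra generated by the $H^0(N_i)$, subject to the quadratic, respectively cubic, relations of $\bar C$. Then $C\to\bar C$ is onto. Its kernel is generated, both as a left and as a right ideal, by elements $g'_i\in C_{i,i+3}$, respectively $g'_i\in C_{i,i+4}$.

In the first case $C$ is the $\mathbb Z$-algebra of a Sklyanin algebra. In the second it is a *Van den Bergh quadric*, and $\dim C_{0,4n}=(2n+1)^2$. Its *anticanonical ring* is $\bigoplus_nC_{0,4n}$, made into a graded ring by the periodicity that the $g'_i$ induce.

**(F4)** On $E$, the map $H^0(L)\otimes H^0(L')\to H^0(L\otimes L')$ is onto if $\deg L\ge2$ and $\deg L'\ge3$. This is classical.

### 2.2. The valuation

Let $\nu$ be the $g$-adic valuation on the function field $D$ of $S$. Write $\mathcal O$ for its valuation ring and $K=k(E)$ for its residue field. The following observation goes back to Artin [Ar].

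**Lemma 2.1.** *The valuation $\nu$ is the only surjective valuation $D^\times\to\mathbb Z$ that is trivial on $k$ and has commutative residue field.*

*Proof.* Let $\mu$ be such a valuation. Filter $R=S[g^{-1}]_0$ by $R_n=S_{3n}g^{-n}$, and put $-c=\min\mu(R_1)\le 0$. If $c=0$, then the simple noncommutative ring $R$ embeds in the residue field of $\mu$, which is impossible.

So $c>0$, and taking leading terms gives a homomorphism $\operatorname{gr}R\to\operatorname{gr}_\mu D$ that is nonzero in every degree. It is injective by (F1) applied to $S^{(3)}$. Hence $\mu=c\nu$ and $c=1$. ∎

Thus $\nu$ and $E$ are the same for every $H$ with function field $D$. All uniformizers $\pi$ induce the same automorphism $f\mapsto\pi^{-1}f\pi$ of $K$. It moves divisors by a translation $p\mapsto p+\tau$, where $\tau\in\operatorname{Pic}^0E$ has infinite order. We write $\delta+n\tau$ for the translate of a divisor $\delta$.

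### 2.3. $\mathbb Z$-algebras and orders in $D$

Let $H$ have function field $D$. In its graded quotient ring choose elements $z_i$ of degree $i$ and $g$-adic valuation zero, with $z_0=1$. Put
$$A_{ij}=z_iH_{j-i}z_j^{-1}\subset\mathcal O,\qquad V_i=A_{i,i+1},\qquad g_i=z_igz_{i+s}^{-1},\qquad \gamma_n=g^nz_{sn}^{-1}.$$

The residues of $A_{ij}$ form $H^0(L_{ij})$, where $L_{ij}=L_i\cdots L_{j-1}$ for certain invertible subsheaves $L_i\subset K$. We put $L_{ji}=L_{ij}^{-1}$. The kernel of the residue map on $A_{ij}$ is $g_iA_{i+s,j}=A_{i,j-s}g_{j-s}$.

Write $A_{ij}(\delta)$ and $V_i(\delta)$ for the spaces of elements whose residue vanishes on $\delta$ as a section. Since the $g_i$ are uniformizers,
$$g_i^{-1}A_{ij}(\delta)g_j=A_{i+s,j+s}(\delta+\tau).\tag{2.1}$$

If $H$ is a Sklyanin algebra, we call $(V_i)$ a *plane*. Then $\deg L_i=3$ and
$$L_{i+1}\cong L_i\otimes\tau.\tag{2.2}$$
To see this, take $z_i=z^i$ and $\pi=gz^{-3}$. Conjugation by $z$ carries $V_i$ to $V_{i+1}$, and it moves divisors by a translation whose cube is $\tau$.

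Conversely, suppose that subspaces $V_i\subset\mathcal O$ with nonzero residues generate a copy of the $\mathbb Z$-algebra of a Sklyanin algebra, and that $V_0V_0^{-1}$ generates $D$. The embedding extends to fractions, so $(V_i)$ is a plane. Here $z_i$ is the fraction of bidegree $(0,i)$ that maps to $1$.

The *order* of $H$ is $\Lambda=H[g^{-1}]_0\subset D$, filtered by
$$\Lambda_n=\{a\in\Lambda:\nu(a)\ge-n\}=A_{0,sn}\gamma_n^{-1}.$$
From now on "order" means a ring of this form. Its *degree* $e$ is the degree of the elliptic algebra $H^{(s)}$, so $\dim\Lambda_n=1+en(n+1)/2$. The order of a plane has degree $9$.

### 2.4. Degrees of modules

Let $C$ be a finitely generated torsion $\Lambda$-module, on either side. For a good filtration we have $\dim C_n=n\deg C+O(1)$, where $\deg C$ is a nonnegative integer. This degree is additive, it vanishes only for finite-dimensional modules, and $\deg(\Lambda/\Lambda a)=-e\nu(a)$.

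Put $C^\vee=\operatorname{Hom}_\Lambda(C,D/\Lambda)=\operatorname{Ext}^1_\Lambda(C,\Lambda)$. Then
$$\deg C^\vee\le\deg C.\tag{2.3}$$
Indeed, with $B=\operatorname{gr}\Lambda$, the module $\operatorname{gr}C^\vee$ is a subquotient of $\operatorname{Ext}_B^1(\operatorname{gr}C,B)$. Up to finite-dimensional modules, $\operatorname{gr}C$ is an extension of $\deg C$ shifted point modules. Finally, $\operatorname{Ext}^1_B(-,B)$ takes point modules to shifted point modules [RSS3, §2].

A *fractional ideal* is a nonzero finitely generated submodule of $D$, taken on the left unless stated otherwise. Define its degree by $\deg\Lambda=0$ and $\deg Q-\deg P=\deg(Q/P)$ for $P\subset Q$. Then $\deg(Pa)=\deg P+e\nu(a)$.

**Lemma 2.2.** *Let $P,Q$ be fractional ideals of $\Lambda$.*

(a) *If a finite-dimensional subspace $U$ generates $P$ and $\min\nu(U)=-v$, then $\dim\Lambda_nU=\dim\Lambda_{n+v}+n\deg P+O(1)$.*

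(b) *The residues of the elements $a\in\mathcal O$ with $Pa\subset Q$ are sections of a single line bundle of degree $\deg Q-\deg P$.*

(c) *If $\deg P=\deg Q$, then $\dim\{a\in D:Pa\subset Q,\ \nu(a)\ge-n\}\le\dim\Lambda_n$.*

(d) *An ascending chain of fractional ideals of bounded degree is stationary.*

*Proof.* Put $P^{(n)}=\{x\in P:\nu(x)\ge-n\}$. This is a good filtration, and $\dim P^{(n)}=\dim\Lambda_n+n\deg P+O(1)$. Both assertions are clear for $P\subset\Lambda$ and are preserved by right multiplication.

(a) The Rees module of $(\Lambda_nU)$ lies in that of $(P^{(n+v)})$, and the quotient is killed by a power of $g$. Modulo $g$, this quotient is a proper quotient of the rank-one torsion-free $B$-module $\operatorname{gr}P$. Hence its Hilbert function is bounded.

(b) By (F1), $\operatorname{gr}P\subset\operatorname{gr}_\nu D$ corresponds to an invertible subsheaf $\mathcal N_P\subset K$. Comparing dimensions gives $\deg\mathcal N_P=\deg P$. If $Pa\subset Q$, then $\mathcal N_P\,\bar a\subset\mathcal N_Q$.

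(c) Apply (b) to $P$ and $Q\pi^i$ for each $i\le n$, and use Riemann–Roch.

(d) Suppose the degree is constant from $P$ onwards, and choose $x\ne0$ with $Px\subset\Lambda$. For every later member $Q$, the fractional ideal $Qx+\Lambda$ has degree zero. By (c) it equals $\Lambda$. Since $\Lambda$ is noetherian, the chain is stationary. ∎

## 3. Boundary sheaves

Let $\Omega$ be a left noetherian $k$-algebra. An *$\Omega$–$A$-module* is a sequence of left $\Omega$-modules $P_j$ with a commuting right action $P_i\otimes A_{ij}\to P_j$. This is the same as a graded $\Omega\otimes H^{\rm op}$-module. Put $(Pg)_j=P_{j-s}g_{j-s}$.

By (F1), $P/Pg$ determines a quasi-coherent sheaf $\partial P$ on $E$ with an action of $\Omega$. There are natural maps
$$(P/Pg)_j\longrightarrow H^0(\partial P\otimes L_{0j}),\tag{3.1}$$
under which $A$ acts by multiplication of sections. The functor $\partial$ is exact on modules killed by $g$. The free module $A_{i\bullet}$ has boundary $L_{0i}^{-1}$.

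**Lemma 3.1.** *A finitely generated $\Omega$–$A$-module $P$ is noetherian. For $j\gg0$, the map (3.1) is bijective and $H^1(\partial P\otimes L_{0j})=0$.*

*Proof.* By Hilbert's basis theorem, locally finitely generated $\Omega\otimes\mathcal O_E$-modules are noetherian. Each is a quotient of a finite sum of sheaves $\Omega\otimes L$ with $L$ invertible. Hence its $H^1$ vanishes after twisting by $L_{0j}$ for $j\gg0$.

Let $F$ be a finite sum of modules $\Omega\otimes(A_{i\bullet}/A_{i\bullet}g)$, and let $Y\subset F$ be a submodule. Choose another such sum $F'$ and a map $F'\to Y$ that is onto on sheaves. For $j\gg0$, the composite $F'_j\to Y_j\to H^0(\partial Y\otimes L_{0j})$ is onto, and its second map is injective. Therefore $Y$ is finitely generated, and (3.1) is eventually bijective for $Y$ and for $F/Y$.

This proves the lemma for modules killed by $g$. The noetherian property lifts through the central element $g$ of positive degree, by the usual argument [ATV1, Lemma 8.2]. ∎

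Inverting $g$, we see that finitely generated bimodules over two orders are noetherian.

Now suppose that $P$ is finitely generated and $g$-torsion-free, and let $\mathcal Z$ be an $\Omega$-equivariant quotient of $\partial P$. The *modification of $P$ along $\mathcal Z$* is the submodule
$$P'_j=\ker\bigl(P_j\to H^0(\mathcal Z\otimes L_{0j})\bigr).$$
These maps are onto for $j\gg0$. The exact sequence $0\to Pg/P'g\to P'/P'g\to P/Pg\to P/P'\to0$ gives
$$0\to\mathcal Z^\tau\to\partial P'\to\partial P\to\mathcal Z\to0.\tag{3.2}$$
Here $\mathcal Z^\tau$ is the translate of $\mathcal Z$ by $\tau$, tensored with a line bundle. This follows from $(xg_i)(g_i^{-1}ag_j)=(xa)g_j$. Modifications of this kind are familiar from [V1, RSS3].

## 4. Quadratic transformations and quadrics

In this section $V$ is a plane. For points in general position the constructions below are due to Presotto and Van den Bergh [PV, P]. We also need special positions, so we give proofs.

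**Lemma 4.1.** *Let $\delta$ be an effective divisor.*

(a) *If $x\in A_{i,l-3}$ and $xg_{l-3}\in A_{ij}(\delta)A_{jl}(\delta+\tau)$, then $x$ vanishes on $\delta$.*

(b) *If $\deg\delta=3$ and $V_i(\delta)=0$, then $g_i\in A_{i,i+2}(\delta)V_{i+2}$.*

(c) *If $\deg\delta=3$ and $W=A_{02}(\delta)$, then $WW^{-1}$ generates $D$ as a division algebra.*

*Proof.* Let $I=(A_{ij}(\delta))_j$. This is the modification of $A_{i\bullet}$ along $\mathcal Z=L_{0i}^{-1}|_\delta$.

(a) By (3.2), $\partial I/\mathcal Z^\tau$ is locally free. Hence $\mathcal Z^\tau$ injects into $\partial I|_{\delta+\tau}$. The image of $xg_{l-3}$ in this restriction is the translate of $x|_\delta$. On the other hand, every element of $I_jA_{jl}(\delta+\tau)$ has zero image there.

(b) The module $A_{i\bullet}/I$ has no nonzero finite-dimensional submodule, so $I$ has projective dimension at most one. Its lowest generators are three elements of degree $i+2$. In a minimal resolution, independent linear relations among these form part of a basis of the free module of relations. The kernel of $A_{i+2,\bullet}^3\to A_{i\bullet}$ has rank two, so there are at most two such relations.

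Thus $A_{i,i+2}(\delta)V_{i+2}$ has dimension at least $7$. It therefore equals the seven-dimensional space $A_{i,i+3}(\delta)$, which contains $g_i$.

(c) Let $D_i$ be the division algebra generated by $V_iV_i^{-1}$. We first show that $D_i=D$. By (2.2), for any point $p$ there are bases $u,v$ of $V_i(p)$ and $u',v'$ of $V_{i+1}(p+\tau)$ with $uv'=vu'$. The algebra $w^{-1}D_iw$ is independent of $0\ne w\in V_i$, and it contains $u^{-1}v=v'u'^{-1}$. Two such pencils span $V_{i+1}$ and share a nonzero element, so $w^{-1}D_iw\supset D_{i+1}$. Induction gives $A_{ij}A_{ij}^{-1}\subset D_i$ for all $j\geq i$, and hence $D_i=D$.

Let $F$ be the division algebra generated by $WW^{-1}$. For $p$ in $\delta$ we have $V_0(p)V_1(\delta-p)\subset W$, so $F$ contains the ratios of $V_0(p)$. If $\delta$ contains two distinct points, this gives $F=D$.

Finally let $\delta=3p$. For $i=0,1$, choose $0\ne\ell_i\in V_i(2p)$ and $u_i\in V_i(p)\setminus V_i(2p)$. Put $w=\ell_0\ell_1\in W$. Then
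$$u_0u_1w^{-1}=(u_0\ell_1w^{-1})(\ell_0u_1w^{-1})\in F.$$
Since $\ell_0V_1\subset W+ku_0u_1$, we get $\ell_0(V_1\ell_1^{-1})\ell_0^{-1}\subset F$. Again $F=D$. ∎

**Proposition 4.2.**

(a) *For every effective $\delta$ of degree three, the spaces $V^\delta_n=A_{2n,2n+2}(\delta+n\tau)$ form a plane.*

(b) *Let $p,q\in E$ with $q\notin\{p,p+\tau\}$, and let $\delta$ be the divisor $(p)+(q)$. The spaces*
$$U_{2n}=V_{2n}(p+n\tau),\qquad U_{2n+1}=V_{2n+1}(q+n\tau)$$
*generate a Van den Bergh quadric $C$ in $D$. We have $C_{2n,2n+2}=A_{2n,2n+2}(\delta+n\tau)$ and $\nu(g_i')=1$.*

*Proof.* In both cases the residue map identifies the given spaces with the spaces $H^0(N_i)$ for certain line bundles $N_i$. By (2.2), these bundles satisfy (F3). Let $C$ be the corresponding $\mathbb Z$-algebra. We first check that its relations hold in $D$.

In (a), Lemma 4.1(a) shows that the residue map is injective on $V_n^\delta V^\delta_{n+1}$ whenever $V_{2n}(\delta+n\tau)=0$. So $\dim V^\delta_nV^\delta_{n+1}\le6$ on a dense open subset of $\operatorname{Sym}^3E$, and hence everywhere by semicontinuity. The image in $K$ has dimension $6$ by (F4), so the residue map is always injective on this product.

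In (b), Lemma 4.1(a) shows that $g_i\notin U_iU_{i+1}U_{i+2}$. So the residue map is injective on this product.

We obtain a homomorphism $\psi:C\to D$ that lifts $C\to\bar C$. Since the $g'_i$ generate the same left and right ideal, either every $\psi(g'_i)$ vanishes or none does. If all vanish, then $\psi$ induces a homomorphism from the fraction field $K$ of $\bar C$ to $D$. By Lemma 4.1(c) it is onto, which is absurd. In case (b) we apply that lemma after adding a point to $\delta$.

So no $\psi(g'_i)$ vanishes. A homogeneous element of $\ker\psi$ has zero residue, so it equals $g_i'y$ with $\psi(y)=0$. By induction $\psi$ is injective.

Assertion (a) now follows from Lemma 4.1(c) and §2.3. In (b), $\psi(g'_i)$ is a nonzero element of $V_ig_{i+1}$, so it has valuation one. ∎

## 5. Lattices and bimodules

Fix an order $\Lambda$ of degree $e$. Let $A$ be as in §2.3, with order $\Lambda'$ of degree $e'$. No relation between $\Lambda$ and $A$ is assumed.

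A *lattice* is a nonzero finitely generated $\Lambda$–$A$-module $P$ with $P_j\subset D$, both actions being multiplication in $D$.

**Lemma 5.1.** *For a lattice $P$, the sheaf $\partial P$ is killed by the ideal of some effective divisor. The module $G=H^0(\partial P)$ is a finitely generated torsion $\Lambda$-module, and $(P/Pg)_j\cong G$ for $j\gg0$.*

*Proof.* Let $0\ne x\in P_i$, and choose $r\in\Lambda$ with $\nu(r)=-1$. Write $(rx)^{-1}x=ba^{-1}$ with $a,b\in A_{ij}$. After cancelling powers of $g$, we have $\nu(a)=0$ and $\nu(b)=1$. Then $xa=(rx)b\in(Pg)_j$.

So each of the finitely many generators of $P$ gives a torsion section of $\partial P$. The remaining assertions follow from Lemma 3.1. ∎

Put $M_n=P_{sn}\gamma_n^{-1}$. Then $M_n\Lambda'_1\subset M_{n+1}$, with equality for $n\gg0$. Hence $M=\bigcup M_n$ is a finitely generated $\Lambda$–$\Lambda'$-subbimodule of $D$. Its *layers* $M_n/M_{n-1}$ are isomorphic to $G$ for $n\gg0$.

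Conversely, every nonzero finitely generated subbimodule $M=\Lambda U\Lambda'$, with $\dim U<\infty$, arises from the lattice $P_j=\Lambda UA_{0j}$. Define its left and right *slopes* by
$$\lambda(M)=e+\lim_n\frac{\deg_\Lambda(\Lambda U\Lambda'_n)}n=e+\deg G,\qquad \rho(M)=e'+\lim_n\frac{\deg_{\Lambda'}(\Lambda_nU\Lambda')}n.$$
They do not depend on $U$. We have
$$\deg P_j=\lambda(M)\,j/s+O(1).\tag{5.1}$$

**Lemma 5.2.** *For $0\ne a\in\Lambda'$, the left module $M/Ma$ is finitely generated and torsion, of degree $-\nu(a)\lambda(M)$.*

*Proof.* Put $i=-\nu(a)$. Multiplication by $a$ maps the $n$th layer to the $(n+i)$th. For $n\gg0$ it acts as the section defined by $\gamma_n^{-1}a\gamma_{n+i}$. By (2.1), the zero divisor of this section is a fixed divisor translated by $n\tau$. Since $\tau$ has infinite order, it eventually misses the support of $\partial P$.

Thus $a:M/M_n\to M/M_{n+i}$ is bijective for $n\gg0$. It follows that $M/Ma\cong M_{n+i}/M_na$, which has degree $i\deg G+ie$. ∎

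**Lemma 5.3.** *Suppose that $\Lambda'=R$ is the order of a plane. Then $M$ is flat over $R$. For every finitely generated torsion left $R$-module $C$,*
$$\deg_\Lambda(M\otimes_RC)=\tfrac19\lambda(M)\deg_RC.$$
*In particular, $3$ divides $\lambda(M)$.*

*Proof.* Torsion-free modules over a hereditary noetherian domain are flat. So both sides are additive in $C$. By Lemma 5.2 they are finite, and they agree for $C=R/Ra$.

By (F1), $G_0(R)$ is generated by the classes $r_i$ of $S[g^{-1}]_i$. These satisfy $r_{i+3}=r_i$ and $r_i-3r_{i-1}+3r_{i-2}-r_{i-3}=0$. Thus $3r_i=3r_{i+1}$, and every class of rank zero is torsion. Now use the localization sequence
$$K_1(D)\to K_0(\text{torsion modules})\to G_0(R).$$
It shows that a positive multiple of $[C]$ is an integer combination of classes $[R/Ra]$. This proves the formula. For the last assertion take a line module, which has $\deg_RC=3$. ∎

The next lemma compares a birational map with its inverse.

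**Lemma 5.4.**

(a) *We have $\lambda(M)=\rho(M)$.*

(b) *Let $R$ be the order of a plane, and let $N\subset D$ be a nonzero finitely generated $R$–$\Lambda$-bimodule. There is a nonzero finitely generated $\Lambda$–$R$-bimodule $M'\subset D$ with $\lambda(M')\le\lambda(N)$.*

*Proof.* (a) Put $h(m,n)=\dim\Lambda_mU\Lambda'_n$. Apply Lemma 3.1 to $\bigoplus_{m,n}\Lambda_mU\Lambda'_n$, taking $\Omega$ to be the Rees ring of $\Lambda$. We get $n_0$, independent of $m$, and coherent sheaves $\mathcal F_m$ on $E$ such that
$$h(m,n)-h(m,n-1)=\chi(\mathcal F_m\otimes L_{0,sn})\qquad(n\ge n_0).$$
So $h$ is a polynomial of degree at most two in $n$ for $n\ge n_0$. The symmetric statement holds for $m$. By interpolation, $h$ is a polynomial for $m,n\gg0$.

By Lemma 2.2(a), for fixed large $n$ the coefficient of $m$ in $h$ is $en+\deg(\Lambda U\Lambda_n')$ plus a constant. Hence the coefficient of $mn$ is $\lambda(M)$. By symmetry it is also $\rho(M)$.

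(b) In this part $L_{ij}$ refers to the elliptic algebra whose order is $\Lambda$. Let $N=\bigcup N_n$ be the filtration given by a lattice, and let $\eta$ be an effective divisor that kills its boundary sheaf. Put
$$J_n=\{x\in D:N_nx\subset R\}.$$
These are fractional right ideals of $R$, and $\Lambda_1J_n\subset J_{n-1}$. Since $R$ is hereditary, $J_{n-1}/J_n\cong(N_n/N_{n-1})^\vee$, compatibly with the action of $\operatorname{gr}\Lambda$.

Choose $r$ with $re\ge\deg\eta+3$. Then choose $n$ so large that (3.1) is bijective in all degrees at least $n-r$. Put
$$X_{-1}=J_n,\qquad X_i=\Lambda_iJ_{n-1},\qquad Y_i=X_i/X_{i-1}\qquad(i\ge0).$$
A section with no zero on $\eta$ acts bijectively between consecutive layers of $N$ in this range, and hence between their duals. By induction $X_i=J_{n-1-i}$ for $i\le r$. In particular $\deg Y_r\le\lambda(N)-9$, by (2.3).

There are compatible surjections $H^0(L_{n-i,n})\otimes Y_0\to Y_i$. For $i=r$, the sections vanishing on $\eta$ act as zero. By (F4) the same holds for all $i\ge r$, so $Y_i$ is a quotient of $H^0(L_{n-i,n}|_\eta)\otimes Y_0$. A section of $L_{n-i-1}$ with no zero on $\eta$ therefore maps $Y_i$ onto $Y_{i+1}$.

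Thus $\deg Y_i\le\lambda(N)-9$ for all $i\ge r$. The bimodule $M'=\bigcup X_i$ has $\rho(M')\le\lambda(N)$, and (a) finishes the proof. ∎

## 6. Noether's inequality

From now on $V$ is a plane, with $\mathbb Z$-algebra $A$ and order $R$, and $\Lambda$ is any order of degree $e$. Define
$$d=d(V)=\tfrac13\min_M\lambda(M),$$
where $M$ runs over the nonzero finitely generated $\Lambda$–$R$-subbimodules of $D$. By Lemma 5.3, $d$ is an integer. Call a lattice *minimal* if it attains this value, that is, if $\deg P_j=dj+O(1)$.

Call $P$ *separated* if the support of $\partial P$ meets each $\tau$-orbit at most once. Separated minimal lattices exist. Indeed, suppose that an orbit contains several points of the support, and let $p$ be the first. Modify $P$ along the whole stalk at $p$. By (3.2), this replaces $p$ in the support by $p+\tau$. It changes $\deg P_j$ by a constant for $j\gg0$, so it preserves minimality. Finitely many such steps separate $P$.

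Fix a separated minimal lattice $P$, with bimodule $M$. Decompose $G=\bigoplus_pG_p$ into stalks, and let $t$ denote a local parameter at the point under consideration. Define the *multiplicities*
$$m_{p,j}=\deg(t^{j-1}G_p/t^jG_p)\qquad(j\ge1).$$
They are nonincreasing in $j$. List them all as $m_1\ge m_2\ge\cdots$, padded with zeros. For each $r$ there is then an effective divisor $\delta$ of degree $r$ with
$$\deg H^0(\partial P|_\delta)=m_1+\dots+m_r.\tag{6.1}$$

**Lemma 6.1.** *For $n\gg0$ and all $r\ge1$, we have $M_{n+r}/M_n\cong G^{\oplus r}$ as left $\Lambda$-modules.*

*Proof.* Take $n$ so large that (3.1) is bijective in all degrees at least $3n$. By separatedness, the points $p-l\tau$ with $p\in\operatorname{supp}\partial P$ and $n<l\le n+r$ are distinct.

Choose general $u,w\in R_1$. Then the section defined by $w$ vanishes at none of these points, and the residue $f$ of $uw^{-1}$ takes distinct values on them. Right multiplication by $u$ and by $w$ gives two maps
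$$M_{n+r}/M_n\longrightarrow M_{n+r+1}/M_{n+1},$$
and the second is bijective.

The first map followed by the inverse of the second is a filtered $\Lambda$-endomorphism of $M_{n+r}/M_n$. On the summand $G_p$ of the $l$th layer, it acts as the scalar $f(p-l\tau)$ plus a nilpotent operator. Its generalized eigenspaces therefore split the filtration. ∎

**Theorem 6.2.** *The multiplicities satisfy*
$$\sum_im_i=3d-e,\qquad\sum_im_i^2\ge d^2-e.$$

*Proof.* The equality says that $\lambda(M)=e+\deg G$.

For the inequality, fix $n$ as in Lemma 6.1 and choose $x\in D^\times$ with $M_nx\subset\Lambda$. Put
$$N=Rx\Lambda,\qquad Y=MN=Mx\Lambda.$$
We bound the slope of the $\Lambda$-bimodule $Y$ from both sides.

*Upper bound.* Let $Y^+\subset D$ be the preimage of the image of the evaluation map
$$\bigoplus_pG_p\otimes_{k[t]}G_p^\vee\longrightarrow D/\Lambda.$$
It is a finitely generated $\Lambda$-bimodule, and $Y^+/\Lambda$ contains the image of every homomorphism $G\to D/\Lambda$.

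The module $(Mx+\Lambda)/\Lambda$ is a quotient of $M/M_n$. By Lemma 6.1 it is a sum of images of $G$. Hence $Y\subset Y^+$, and in particular $Y$ is finitely generated.

Choose a finite-dimensional $t$-stable generating subspace $U_p\subset G_p^\vee$, and put $U_{p,l}=U_p\Lambda_l$. Let $u_j$ be the number of Jordan blocks of $t$ on $U_{p,l}$ of size at least $j$. Since $\deg(G_p/t^jG_p)=m_{p,1}+\dots+m_{p,j}$, we have
$$\deg(G_p\otimes_{k[t]}U_{p,l})=\sum_jm_{p,j}u_j.$$
The kernel of $t^j$ on $G_p^\vee$ is $(G_p/t^jG_p)^\vee$. So (2.3) gives
$$u_1+\dots+u_j=\dim\ker(t^j|U_{p,l})\le l\,(m_{p,1}+\dots+m_{p,j})+O(1).$$
As $m_{p,j}$ is nonincreasing in $j$, summation by parts gives
$$\deg(G_p\otimes_{k[t]}U_{p,l})\le l\sum_jm_{p,j}^2+O(1).$$

The images of these tensor products define an exhaustive filtration $Y^+_l$ of $Y^+$, with $Y^+_l\Lambda_1\subset Y^+_{l+1}$ and $\deg Y_l^+\le l\sum m_i^2+O(1)$. A finite generating set of $Y$ lies in some $Y^+_l$. Therefore
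$$\lambda(Y)\le e+\sum_im_i^2.$$

*Lower bound.* By flatness, $M\otimes_RN$ embeds in $M\otimes_RD=D$, so $Y\cong M\otimes_RN$. For $a\in\Lambda$ we get $Y/Ya\cong M\otimes_R(N/Na)$. Lemmas 5.2 and 5.3 now give
$$\lambda(Y)=\tfrac19\lambda(M)\lambda(N).$$
We have $\lambda(M)=3d$, and $\lambda(N)\ge3d$ by Lemma 5.4(b). Hence $\lambda(Y)\ge d^2$. ∎

## 7. Lowering the degree

Replacing $P_j$ by $P_{j+3}g_j^{-1}$ translates the boundary sheaf of a lattice by $-\tau$, up to a line bundle, and preserves its slope. So the hypothesis $P_0\ne0$ in the next proposition can always be arranged.

**Proposition 7.1.** *Let $P$ be a minimal lattice with $P_0\ne0$, not necessarily separated. Let $\delta$ be an effective divisor and $b$ an integer. Assume that $(b,\deg\delta)$ is $(1,1)$, $(2,2)$ or $(2,3)$, or that $b=3$ and $\deg\delta\le6$. Put*
$$W_n=A_{bn,bn+b}(\delta+n\tau),\qquad Q_n=P_0W_0\cdots W_{n-1},\qquad\mu=\deg H^0(\partial P|_\delta).$$
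*Then $\deg Q_n\le(bd-\mu)n+O(1)$.*

*Proof.* Write $\delta_n=\delta+n\tau$.

*Step 1: conditions imposed in high degree.* Put $P^{[0]}=P$. Let $P^{[n+1]}$ be the modification of $P^{[n]}$ along $\mathcal Z_n=\partial P^{[n]}|_{\delta_n}$.

A local equation of $\delta_{n+1}$ acts on $H^0(\partial P^{[n+1]})$, and its kernel and cokernel have the same degree. The cokernel is $H^0(\mathcal Z_{n+1})$. By (3.2), the kernel contains $H^0(\mathcal Z_n^\tau)$. Hence $\deg H^0(\mathcal Z_n)\ge\mu$ for every $n$.

By induction $Q_n\subset P^{[n]}_{bn}$. So for each fixed $n$,
$$\deg(Q_nA_{bn,j})\le\deg P_j-n\mu\qquad(j\gg0).\tag{7.1}$$

*Step 2: a generation statement.* We claim that there is $n_0\ge0$ such that
$$W_lA_{bl+b,j}=A_{bl,j}(\delta_l)\qquad(l\ge n_0,\ j\ge bl+b).\tag{7.2}$$
By (F4) this holds modulo $g$. It therefore suffices to show that $g_{bl}\in W_lA_{bl+b,bl+3}$.

This is clear for $b=3$. In the case $(2,3)$ it follows from Lemma 4.1(b), unless $\mathcal O_E(\delta_l)\cong L_{2l}$. By (2.2), that happens for at most one $l$. In the other two cases we have $W_lA_{bl+b,bl+2}=A_{bl,bl+2}(\delta_l)$, and we apply Lemma 4.1(b) after adding general points to $\delta_l$.

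*Step 3: descending to degree $bn$.* Let $P^*\subset P$ be the lattice generated by $Q_{n_0}$ in degree $bn_0$. By minimality of $P$, there is a constant $c$ with $\deg P_j-\deg P^*_j\le c$ for $j\gg0$.

Let $n>n_0$ and $j\ge bn$. Choose $v\in V_j$ with no zero on $\delta_l$ for $n_0\le l<n$. For these $l$, the space $A_{bl,j}$ surjects onto $H^0(L_{bl,j}|_{\delta_l})$. Hence (7.2) gives
$$A_{bl,j+1}=A_{bl,j}v+W_lA_{bl+b,j+1}.$$
Iterating, we obtain $P^*_{j+1}=P^*_jv+Q_nA_{bn,j+1}$.

Thus $\deg(P_j^*/Q_nA_{bn,j})$ is nonincreasing for $j\ge bn$. By (7.1) it is at least $n\mu-c$ for large $j$, and hence also for $j=bn$. So
$$\deg Q_n\le\deg P_{bn}-n\mu+c=(bd-\mu)n+O(1).\qquad∎$$

**Theorem 7.2.** *After finitely many quadratic transformations of $V$, the data $(d;m_1,m_2,\dots)$ of a separated minimal lattice are either*

- *$(3;1,\dots,1)$, with $9-e$ entries equal to $1$; or*
- *$(4;2,2)$, with $e=8$.*

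*Proof.* Among the planes obtainable from $V$, choose one for which $d$ is smallest. We derive three constraints.

First apply Proposition 7.1 with $(b,\deg\delta)=(2,3)$ and $\delta$ as in (6.1). Then $(Q_n)$ is a lattice for the plane $V^\delta$. So $d\le d(V^\delta)\le2d-m_1-m_2-m_3$, which gives
$$m_1+m_2+m_3\le d.$$

Next apply it with $(b,\deg\delta)=(1,1)$. The residues of $W_n$ form a two-dimensional space, so $\deg Q_{n+1}-\deg Q_n\ge2$ by Lemma 2.2(b). Hence $m_1\le d-2$. The same lemma applied to $P_jV_j\subset P_{j+1}$ gives $d\ge3$.

By Theorem 6.2,
$$\Sigma:=\sum_im_i(m_i-1)\ge d(d-3).\tag{7.3}$$
If $d=3$, then $m_1\le1$, and we have the first alternative. Assume $d\ge4$, and write $(\alpha,\beta,\gamma)=(m_1,m_2,m_3)$.

*Case $\beta\le1$.* Then $\Sigma\le(d-2)(d-3)$, contradicting (7.3).

*Case $\gamma\ge2$.* Since $\sum m_i<3d$, we have
$$\Sigma<\alpha(\alpha-1)+\beta(\beta-1)+(\gamma-1)(3d-\alpha-\beta).$$
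Subtract the right side from $d(d-3)$. The result is increasing in $d$ for $d\ge\alpha+\beta+\gamma$. At $d=\alpha+\beta+\gamma$ it equals $2(\alpha\beta-\gamma^2)\ge0$. This contradicts (7.3).

*Case $\beta\ge2$ and $\gamma\le1$.* Then
$$d(d-3)\ge(\alpha+\beta)(\alpha+\beta-3)=\Sigma+2(\alpha-1)(\beta-1)-2.$$
So (7.3) forces $\alpha=\beta=2$ and $d=4$. It follows that $\gamma=0$ and $e=8$. ∎

## 8. Proofs of the main theorems

### Proof of Theorem B

Let $\Lambda$ be the order of $T$, and choose $V$ and $P$ as in Theorem 7.2. In particular $e\le9$. We construct a filtered subalgebra $\Gamma=\bigcup\Gamma_n$ of $D$ with
$$\nu(\Gamma_n)\ge-n,\qquad\dim\Gamma_n\ge\dim\Lambda_n,\qquad\deg(P_0\Gamma_n)\text{ bounded above}.\tag{8.1}$$

*The case $(3;1,\dots,1)$.* Take $b=3$ and $\delta$ of degree $9-e$ as in (6.1). Put $\Gamma_n=W_0\cdots W_{n-1}\gamma_n^{-1}$. By (2.1), $\Gamma_n=\Gamma_1^n$, so the Rees ring of $\Gamma$ is $S^{(3)}(\delta)$.

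By (F4), $\dim\Gamma_n-\dim\Gamma_{n-1}\ge en$. Proposition 7.1 gives $\deg Q_n\le en+O(1)$. Since $P_0\Gamma_n=Q_n\gamma_n^{-1}$, condition (8.1) holds.

*The case $(4;2,2)$.* If the two multiplicities lie at different points $p,q$, these points are in different orbits. If both lie at one point $p$, modify $P$ along its fibre at $p$, and then along the new fibre at $p+\tau$. By (3.2), the resulting minimal lattice has stalks $tG_p$ at $p$ and $G_p/tG_p$ at $q=p+2\tau$.

In either situation $q\notin\{p,p+\tau\}$, and $\delta=(p)+(q)$ has $\mu=4$. Let $C$ be the quadric of Proposition 4.2(b), and put
$$\Gamma_n=C_{0,4n}(g'_0g'_4\cdots g'_{4n-4})^{-1}.$$
The Rees ring of $\Gamma$ is the anticanonical ring of $C$, and $\dim\Gamma_n=(2n+1)^2=\dim\Lambda_n$. Proposition 7.1 with $b=2$ gives $\deg(P_0C_{0,4n})\le8n+O(1)$. So (8.1) holds again.

*Conclusion.* By Lemma 2.2(d), $J=P_0\Gamma$ is a fractional ideal of $\Lambda$. By Lemma 2.2(c) and (8.1),
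$$\Gamma_n=\{a\in D:Ja\subset J,\ \nu(a)\ge-n\}.$$
Multiply $J$ on the right into $\Lambda$, conjugating $\Gamma$ accordingly. Then $I=\bigoplus_n(J\cap\Lambda_n)g^n$ is a graded left ideal of $T$. Its endomorphism ring, acting on the right, is $\bigoplus_n\Gamma_ng^n$. ∎

### Proof of Theorem A

Let $S'$ be the Sklyanin algebra of $V'$, with central element $g'$ and order $\Lambda$. Here $e=9$. By Theorem 7.2, after quadratic transformations we may assume that $V$ has a lattice $P$ with $\deg G=0$. Since $\Lambda$ is simple, $G=0$. We show that $V$ is now equivalent to $V'$.

We have $P_{j+3}=P_jg_j$ for $j\gg0$. Redefine the remaining $P_j$ so that this holds for all $j\in\mathbb Z$. The inclusions $P_jV_j\subset P_{j+1}$ persist, by (2.1).

*Step 1: passing to graded modules.* For a fractional ideal $J$ of $\Lambda$, let $J^\sharp$ be the span of the homogeneous elements of $S'[g'^{-1}]J$ that have nonnegative $g'$-adic valuation. Then $\Lambda^\sharp=S'$ and $(Ja)^\sharp=J^\sharp ag'^{-\nu(a)}$.

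Since $\Lambda$ is hereditary, $J$ is a finite intersection of modules $\Lambda a$. Since $S'[g'^{-1}]$ is strongly graded, $J^\sharp$ is a finite intersection of free rank-one $S'$-modules, and hence a second syzygy. By (F1), it has projective dimension at most one, and $\operatorname{Ext}^1(J^\sharp,S')$ is finite-dimensional. So $\operatorname{Ext}^1(J^\sharp,J^\sharp)$ is finite-dimensional as well.

*Step 2: $N=P_j^\sharp$ is free.* We use the numerical invariant of rank-one modules from [DV, NS]. After shifting the grading, the Hilbert series of $N$ is $q(x)/(1-x)^3$, where
$$q(x)=1-c(1-x)^2+O\bigl((1-x)^3\bigr).$$
Thus $\dim N_m=\binom{m+2}2-c$ for $m\gg0$.

Apply $\operatorname{Hom}(-,N)$ to a free resolution of $N$. The Hilbert series of $\operatorname{End}N$, minus that of $\operatorname{Ext}^1(N,N)$, is $q(x)q(x^{-1})/(1-x)^3$. Hence
$$\dim(\operatorname{End}N)_m=\binom{m+2}2-2c\qquad(m\gg0).$$
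The space $A_{j,j+3n}(g_jg_{j+3}\cdots g_{j+3n-3})^{-1}$ stabilizes $P_j$. It supplies $\binom{3n+2}2$ independent endomorphisms of $N$ of degree $3n$. Therefore $c\le0$.

Evaluating the Hilbert polynomials of the free resolution at zero gives
$$1-c=\dim N_0+\dim\operatorname{Hom}(N,S')_{-3}-\dim\operatorname{Ext}^1(N,S')_{-3}.$$
A nonzero map $N\to S'(-3)$ would be injective, which the Hilbert polynomials rule out. Hence $N_0\ne0$.

A nonzero element of $N_0$ gives an inclusion $S'\subset N$ whose cokernel has GK-dimension at most one. By (F1) this inclusion splits. Since $N$ is torsion-free, $N\cong S'$.

*Step 3: comparing the planes.* Return to the original grading, and write $P_j^\sharp=S'y_j$ with $y_j$ homogeneous of degree $a_j$. Then $y_jV_j\subset S'_{a_j-a_{j+1}}y_{j+1}$, so $a_j-a_{j+1}\ge1$. Also $a_j-a_{j+3}=3$, because $P_{j+3}=P_jg_j$.

Hence every difference $a_j-a_{j+1}$ equals one, and
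$$V_j=y_j^{-1}S'_1y_{j+1}.$$
So $V$ is equivalent to $V'$. This proves the first assertion.

*Step 4: generators.* Fix $V$. For each $\delta$ there is a translation of $E$ that carries the line bundles of $V$ to those of $V^\delta$, by (2.2). By (F3) it induces an isomorphism of $\mathbb Z$-algebras. This gives an automorphism $\kappa_\delta$ of $D$ with $\kappa_\delta(V)$ equivalent to $V^\delta$. Shifts of the index are realized by linear automorphisms in the same way.

Quadratic transformation commutes with automorphisms of $D$ and with the changes $V_i\mapsto c_iV_ic_{i+1}^{-1}$, provided $\delta$ is transported accordingly. Let $\varphi\in\operatorname{Aut}_kD$, and take a chain of quadratic transformations from $V$ to a plane equivalent to $\varphi(V)$. Induction along this chain expresses $\varphi$ as a product of linear automorphisms and automorphisms $\kappa_\delta$.

*Step 5: the linear automorphisms.* Suppose that $\varphi(V_i)=c_iV_{i+r}c_{i+1}^{-1}$. The $c_i$ all have the same valuation, and by (2.1) we may take it to be zero.

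The induced automorphism of $E$ then carries $L_i$ to $L_{i+r}$. It fixes $\tau\in\operatorname{Pic}^0E$, so it is a translation by some $a$ with $3a=r\tau$. By (F3), every such $a$ occurs.

If $a=0$, then $r=0$, and $v\mapsto c_0^{-1}\varphi(v)c_1$ is a scalar on $V_0$. Since $V_0V_0^{-1}$ generates $D$, the automorphism $\varphi$ is conjugation by $c_0$. The inner automorphisms induce exactly the translations in $\mathbb Z\tau$. So the linear automorphisms modulo the inner ones form the group
$$\{a:3a\in\mathbb Z\tau\}/\mathbb Z\tau\cong(\mathbb Z/3)^3.\qquad∎$$
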